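\documentclass[11pt]{amsart}
\usepackage[a4paper, margin=1.2in]{geometry}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremap}{Theorem A$^\prime$}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\m}{\mathfrak m}
\newcommand{\ida}{\mathfrak a}
\newcommand{\idb}{\mathfrak b}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\PP}{\mathbf P}
\numberwithin{equation}{section}

\title[The Kurosh problem for Hopf algebras]{The Kurosh problem for Hopf algebras and restricted enveloping algebras}
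\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Kurosh problem, Hopf algebras, restricted Lie algebras, self-similarity, singular ideal, Jacobson radical}
\subjclass[2020]{16N40, 16N20, 16S30, 16T05, 17B50}

\begin{document}

\begin{abstract}
We construct, over every field of positive characteristic, a two-generated infinite dimensional Hopf algebra in which each element is the sum of a scalar and a nilpotent. This solves the Kurosh problem for Hopf algebras in the negative, and it shows that a local Hopf algebra need not be locally finite. The example is the restricted enveloping algebra of an explicit Lie algebra defined by a self-similar recursion.

The main tool is an analogue for restricted enveloping algebras of the singular ideal of Steinberg and Szak\'acs. We prove that this ideal is always locally nilpotent, which reduces questions about the radical to the iteration of polynomial maps on pairs of matrices.

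Over each countable algebraically closed field of positive characteristic, we also obtain a two-generated restricted enveloping algebra whose Jacobson radical is not nil. It is local, but it ceases to be local under every proper extension of the field.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with two finiteness questions about a finitely generated Hopf algebra $H$ over a field. Must $H$ be finite dimensional if all its elements are algebraic? Must it be finite dimensional if it is local, that is, if its augmentation ideal is its Jacobson radical? The first question is the Kurosh problem within the class of Hopf algebras. We answer both in the negative in every positive characteristic.

For associative algebras with no further structure, the Kurosh problem was solved by Golod~\cite{Golod} in 1964. A finitely presented counterexample has recently been announced~\cite{OpenAI}. The Hopf algebra questions originate with group algebras. Herstein proved that a group with an algebraic group algebra in characteristic $0$ is locally finite, and a question usually attributed to Kaplansky asks whether the same holds for a group with a local group algebra; see~\cite{Passman}. In characteristic $p$, the other basic cocommutative Hopf algebras are the restricted enveloping algebras $u(L)$ of restricted Lie algebras. The same difficulty arises for them. For instance, Siciliano and Usefi~\cite{SU} describe the semiperfect algebras $u(L)$ under the hypothesis that $L$ is locally finite.

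There is no shortage of finitely generated infinite dimensional restricted Lie algebras $L$ with a nil $p$-map. They occur inside Golod's algebras, and Petrogradsky~\cite{Petrogradsky} and Shestakov and Zelmanov~\cite{SZ} found self-similar examples, generated by derivations of a truncated polynomial ring; see also~\cite{BartholdiLie}. Petrogradsky, Shestakov and Zelmanov~\cite{PSZ} gave examples of this kind in which the associative algebra generated by the derivations is graded nil for a suitable multigrading. In each case, however, the associative algebra under control is a quotient of $u(L)$, and nothing follows for $u(L)$ itself. One cannot simply impose the relations needed to make a given element of $u(L)$ nilpotent, because only Lie relations are available. As far as we know, no finitely generated infinite dimensional Hopf algebra has previously been shown to be algebraic, or to be local.

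Write $u^+(L)$ for the augmentation ideal of $u(L)$. Our first main result is the following.

\begin{theorema}
For every prime $p$, there is an infinite dimensional two-generated restricted Lie algebra $L$ over $\Fp$ such that the matrix ring $\Mat_m(R\otimes u^+(L))$ is nil for all $m\geq 1$ and all commutative $\Fp$-algebras $R$. In particular, for every field $K$ of characteristic $p$, the two-generated infinite dimensional Hopf algebra $u(K\otimes L)$ is algebraic and local.
\end{theorema}

Together with classical results in characteristic $0$, this decides the cocommutative Kurosh problem over every algebraically closed field.

\begin{theoremap}
Let $K$ be an algebraically closed field. All finitely generated algebraic cocommutative Hopf algebras over $K$ are finite dimensional if and only if $K$ has characteristic $0$.
\end{theoremap}

Our second main result concerns whether the Jacobson radical of a Hopf algebra must be nil. Amitsur~\cite{Amitsur} proved that the radical of any finitely generated algebra over an uncountable field is nil. Over countable fields there are associative counterexamples~\cite{Beidar,SB}. We show that there are counterexamples among restricted enveloping algebras, even for Lie algebras of linear growth.

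\begin{theoremb}
Let $K$ be a countable algebraically closed field of characteristic $p>0$. There is a graded restricted Lie algebra $L$ over $K$, generated by two elements of degree $1$ and with $\dim L_k\leq 2$ for all $k$, such that:
\begin{enumerate}
\item $u(L)$ is local;
\item the Jacobson radical of $u(L)$ is not nil;
\item $u(E\otimes L)$ is not local for any proper field extension $E$ of $K$.
\end{enumerate}
\end{theoremb}

The strategy has a parallel in the work of Steinberg and Szak\'acs on simplicity of inverse semigroup and \'etale groupoid algebras~\cite{SS}. They describe the singular ideal in purely algebraic terms and study it separately from the quotient by it, the essential algebra. For a self-similar group, an element of the group algebra is singular when every word has an extension that annihilates it. Whether this happens can depend on the characteristic, and it can be controlled by the choice of alphabet.

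We work with infinitesimal alphabets. By an \emph{alphabet} we mean a non-zero finite dimensional graded quotient $P$ of the free restricted Lie algebra on $a,b$. A sequence of alphabets $\PP=(P_1,P_2,\ldots)$ determines a two-generated restricted Lie algebra $L(\PP)$, and we call an element of $u(L(\PP))$ singular if all its sections at some level vanish. Each alphabet $P$ also determines a homogeneous non-commutative polynomial $\varphi_P$ in $a,b$. Given a pair $M=(M_a,M_b)$ of elements of an algebra, put
\[P(M)=\bigl(\varphi_P(M)M_a,\ \varphi_P(M)M_b\bigr).\]
We say that $\PP$ \emph{kills} $M$ if $P_n(\cdots P_2(P_1(M))\cdots)=(0,0)$ for some $n$. Theorems~A and~B are deduced from the next result.

\begin{theoremc}
Let $\PP$ be a sequence of alphabets over a field $K$ of characteristic $p>0$ and let $L=L(\PP)$. Then $L$ is infinite dimensional and the singular ideal of $u(L)$ is locally nilpotent. Furthermore:
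\begin{enumerate}
\item for a field extension $E$ of $K$, the algebra $E\otimes u(L)$ is local if and only if $\PP$ kills every pair in $\Mat_m(E)$, for all $m$;
\item if $\PP$ kills every pair in $\Mat_m(R)$, for all $m$ and all commutative $K$-algebras $R$, then all the rings $\Mat_m(R\otimes u^+(L))$ are nil.
\end{enumerate}
\end{theoremc}

Several ingredients have antecedents. Our recursion has the shape of those in~\cite{Petrogradsky,SZ,BartholdiLie}, and for one-dimensional alphabets it is closely related to the inflation of Lie algebras of maximal class due to Caranti, Mattarei and Newman~\cite{CMN}. Our essential algebras are Lie analogues of the thinned algebras of Sidki~\cite{Sidki} and Bartholdi~\cite{Bartholdi}. The latter paper studies the radical through matrix recursions and observes that the answer depends on the field. The two new points are the local nilpotence of the singular ideal, and the existence of alphabets $P$ for which $\varphi_P$ is a polynomial identity of large matrices. The first has no counterpart for groups (Remark~\ref{r:groups}), and we do not settle the special case of group algebras.

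Here is the plan of the paper. Section~\ref{s:prelim} collects the facts we need about restricted enveloping algebras and defines $L(\PP)$. Section~\ref{s:singular} proves that the singular ideal is locally nilpotent. Section~\ref{s:criteria} analyzes the essential algebra and completes the proof of Theorem~C. The last section makes two choices of alphabets, which yield Theorems~A, A$^\prime$ and~B.

\section{Restricted Lie algebras and self-similarity}\label{s:prelim}

Unless stated otherwise, $K$ is a field of characteristic $p>0$ and tensor products are taken over $K$.

\subsection{Restricted enveloping algebras}
Subalgebras and ideals of restricted Lie algebras are understood to be closed under the $p$-map. A restricted Lie algebra $\g$ is \emph{graded} if $\g=\bigoplus_{i\geq 1}\g_i$, where the $\g_i$ are finite dimensional, $[\g_i,\g_j]\subseteq \g_{i+j}$ and $\g_i^{[p]}\subseteq \g_{pi}$. The algebra $u(\g)$ is a Hopf algebra in which the elements of $\g$ are primitive. If $\g$ is graded, then so is $u(\g)$, and $u^+(\g)$ is its part of positive degree.

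We use the following standard facts; see~\cite[Chapter~V]{Jacobson} and~\cite[Chapter~2]{SF}.
\begin{itemize}
\item The ordered monomials in a basis of $\g$, with exponents less than $p$, form a basis of $u(\g)$ (the PBW theorem). Hence, for a subalgebra $\h$, the algebra $u(\h)$ embeds in $u(\g)$, which is free over it on either side.
\item If $\h$ is an ideal, then $\h u(\g)=u(\g)\h$ is the kernel of $u(\g)\to u(\g/\h)$.
\item If a Lie subalgebra of an associative algebra contains the $p$-th powers of the elements of a spanning set, then it is closed under $p$-th powers (Jacobson's formula).
\end{itemize}

Put $X=\{a,b\}$ and let $A=K\langle X\rangle$ be the free associative algebra, graded by word length. The restricted Lie subalgebra $F$ of $A$ generated by $X$ is free on $X$, and $u(F)=A$.

A non-unital algebra $J$ is \emph{locally nilpotent} if each finite subset generates a nilpotent subalgebra. This property passes to subalgebras, quotients and extensions. It also passes to $B\otimes J$ for every $K$-algebra $B$, since a finite subset of $B\otimes J$ lies in $B\otimes J_0$ with $J_0$ nilpotent. In particular, it passes to matrix rings.

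\subsection{Alphabets}
An \emph{alphabet} is a non-zero finite dimensional graded restricted Lie algebra $P$, together with a graded surjection $F\to P$. We write $f\mapsto \overline f$ for the induced surjection $A\to u(P)$. By the PBW theorem, the top degree of $u(P)$ is
\begin{equation}\label{eq:top}
e=(p-1)\sum_{i\geq 1} i\dim P_i\geq 1
\end{equation}
(in this formula $P_i$ is the component of degree $i$), and $u(P)_e$ is one-dimensional. Fix a non-zero linear functional $\omega$ on $u(P)$ that vanishes in all degrees other than $e$. The polynomial of the alphabet is
\[\varphi_P=\sum_{|w|=e}\omega(\overline w)\,w\in A,\]
where $w$ runs over words in $X$. It is non-zero because $A\to u(P)$ is onto.

The dual space $\Lambda=u(P)^*$ is a commutative algebra under convolution, whose identity is the counit. Place $(u(P)_i)^*$ in degree $-i$. Then $\Lambda$ is a graded algebra living in degrees $-e,\ldots,0$, with $\Lambda_0=K$ and $\Lambda_{-e}=K\omega$. So $\Lambda$ is local, with residue map $\varepsilon(\lambda)=\lambda(1)$. For reasons of degree, multiplication by $\omega$ is the rank one operator
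\[\mu\colon\Lambda\to\Lambda,\qquad \mu(\lambda)=\varepsilon(\lambda)\omega.\]

The formula $(\partial_f\lambda)(y)=\lambda(y\overline f)$, for $y\in u(P)$, defines an algebra homomorphism $f\mapsto \partial_f$ from $A$ to $\End(\Lambda)$. If $x\in X$, then $\partial_x$ has degree $1$, and it is a derivation because $\overline x$ is primitive. For a word $w$ we have $\varepsilon(\partial_w\omega)=\omega(\overline w)$. Therefore
\begin{equation}\label{eq:sandwich}
\mu\,\partial_w\,\mu=\omega(\overline w)\,\mu ,
\end{equation}
which is zero unless $|w|=e$. Also, $\partial_w=0$ when $|w|>e$.

The \emph{recursion} associated to $P$ is the algebra homomorphism
\[\psi_P\colon A\to \End(\Lambda)\otimes A,\qquad \psi_P(x)=\partial_x\otimes 1+\mu\otimes x\quad (x\in X).\]
In the analogy with self-similar groups, $\Lambda$ replaces the algebra of functions on a finite alphabet and $\partial_x$ replaces a permutation of the letters. The entries of the matrix $\psi_P(f)$ are the sections of $f$.

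\subsection{The Lie algebra of a sequence of alphabets}\label{ss:sequence}
Let $\PP=(P_1,P_2,\ldots)$ be a sequence of alphabets. From now on, a subscript $j$ marks the objects $e_j$, $\Lambda_j$, $\omega_j$, $\partial_{j,x}$, $\psi_j$ attached to the $j$-th alphabet. Put $\Lambda_{(n)}=\Lambda_1\otimes\cdots\otimes\Lambda_n$ and define
\[\Psi_n\colon A\to \End(\Lambda_{(n)})\otimes A,\qquad \Psi_0=\id,\quad \Psi_n=(\id\otimes\psi_n)\Psi_{n-1}.\]
Identifying elements of $\Lambda_{(n)}$ with multiplication operators, we have
\begin{equation}\label{eq:Psi}
\Psi_n(x)=D_{n,x}\otimes 1+\omega_1\cdots\omega_n\otimes x,\qquad D_{n,x}=\sum_{j=1}^n\omega_1\cdots\omega_{j-1}\partial_{j,x},
\end{equation}
for $x\in X$. The operator $D_{n,x}$ is a derivation of the commutative local algebra $\Lambda_{(n)}$.

These maps respect suitable gradings. Let $d_0=1$ and $d_j=d_{j-1}(e_j+1)$. Multiply the degrees in $\Lambda_j$ by $d_{j-1}$, and those in the final tensor factor $A$ by $d_n$. Then $\omega_1\cdots\omega_j$ has degree $1-d_j$ and $\partial_{j,x}$ has degree $d_{j-1}$. Hence $D_{n,x}$ and $\Psi_n(x)$ are homogeneous of degree $1$. It follows that the kernels of the $\Psi_n$ form an ascending chain of proper graded ideals. Put
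\[S=\bigcup_{n\geq 0}\ker\Psi_n,\qquad L(\PP)=F/(F\cap S).\]
Then $L=L(\PP)$ is a graded restricted Lie algebra generated by the images of $a,b$, which we denote by the same letters. Its enveloping algebra is $u(L)=A/(F\cap S)A$.

\section{The singular ideal}\label{s:singular}

Retain the notation of Subsection~\ref{ss:sequence}. We call the image $I$ of $S$ in $u(L)$ the \emph{singular ideal}, and we call $u(L)/I=A/S$ the \emph{essential algebra}. These definitions resemble those of~\cite{SS}, whose terminology we borrow. The aim of this section is to show that $I$ is locally nilpotent.

\subsection{Current algebras}
We begin with a degree count. For related results on differential polynomial rings, see~\cite{BMS}.

\begin{Lem}\label{l:abelian}
Let $\g$ be a graded restricted Lie algebra and let $V$ be a graded abelian ideal on which the $p$-map vanishes. Then $Vu(\g)$ is locally nilpotent.
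\end{Lem}
\begin{proof}
Fix $d\geq 1$ and let $r=\sum_{i\leq d}\dim V_i$. Since $Vu(\g)=u(\g)V$, we have $(Vu(\g))^s=V^su(\g)$. The space $V^s$ is spanned by products of $s$ elements from a homogeneous basis of $V$, with no element used more than $p-1$ times. At least $s-(p-1)r$ of the factors of such a product have degree greater than $d$. Thus $V^su(\g)$ lives in degrees at least $(s-(p-1)r)(d+1)$, and this exceeds $sd$ when $s$ is large. For such $s$, any product of $s$ elements of $Vu(\g)$ of degree at most $d$ is zero.
\end{proof}

Let $\Lambda$ be any finite dimensional commutative local $K$-algebra with maximal ideal $\m$ and residue map $\varepsilon\colon\Lambda\to K$. The \emph{current algebra} $\Lambda\otimes F$ is a restricted Lie subalgebra of $\Lambda\otimes A$.

\begin{Cor}\label{c:current}
The homomorphism $u(\Lambda\otimes F)\to u(F)$ induced by $\varepsilon\otimes\id$ has a locally nilpotent kernel.
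\end{Cor}
\begin{proof}
For $i\geq 1$, grade $(\Lambda/\m^{i+1})\otimes F$ by the degree in $F$. Its ideal $(\m^i/\m^{i+1})\otimes F$ is abelian with zero $p$-map, because $\m^{2i}\subseteq\m^{i+1}$. By Lemma~\ref{l:abelian}, the surjection
\[u\bigl((\Lambda/\m^{i+1})\otimes F\bigr)\to u\bigl((\Lambda/\m^{i})\otimes F\bigr)\]
has a locally nilpotent kernel. As $\m$ is nilpotent, the map in the statement is a composite of finitely many of these surjections.
\end{proof}

\subsection{Local nilpotence}
Let $\Lambda$ be as above and let $Q$ be a restricted Lie algebra of derivations of $\Lambda$. The \emph{wreath product}
\[W=(Q\otimes 1)\oplus(\Lambda\otimes F)\subseteq\End(\Lambda)\otimes A\]
is closed under commutators, since $[D\otimes 1,\lambda\otimes y]=D(\lambda)\otimes y$. By Jacobson's formula, it is closed under $p$-th powers. It contains $\Lambda\otimes F$ as an ideal with quotient $Q$. The inclusion of $W$ extends to an algebra homomorphism $\pi\colon u(W)\to\End(\Lambda)\otimes A$.

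In general $\m\otimes F$ is not an ideal of $W$, because derivations need not preserve $\m$ in characteristic $p$. Nevertheless, Corollary~\ref{c:current} controls the kernel of $\pi$.

\begin{Prop}\label{p:wreath}
If $u^+(Q)$ is nilpotent, then $\ker\pi$ is locally nilpotent.
\end{Prop}
\begin{proof}
Put $\g=\Lambda\otimes F$ and let $J\lhd u(\g)$ be the kernel in Corollary~\ref{c:current}. We use two $u(W)$-modules. The first is $N=\Lambda\otimes A$, on which $u(W)$ acts through $\pi$. The second is the regular module $U=u(Q)$, on which $W$ acts through $W\to Q$. Let $T$ be the annihilator in $u(W)$ of the tensor product module $U\otimes N$.

Suppose that $u^+(Q)^s=0$. The powers of $u^+(Q)$ give a filtration of $U$ of length $s$ whose factors are trivial modules. Hence $U\otimes N$ has a filtration of length $s$ whose factors are direct sums of copies of $N$. Since $\ker\pi$ annihilates $N$, we obtain $(\ker\pi)^s\subseteq T$. It is therefore enough to prove that $T$ is locally nilpotent.

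Let $q_1,\ldots,q_r$ be a basis of $u(Q)$. By the PBW theorem, it is also a basis of $u(W)$ as a left $u(\g)$-module. Let $\xi=\sum_i g_iq_i\in T$, with $g_i\in u(\g)$. We claim that each $g_i$ lies in $J$. The vector $\nu=1\otimes 1\in N$ is annihilated by $Q$, and $\g$ annihilates $U$. So
\[0=\xi(1\otimes\nu)=\sum_i g_i(q_i\otimes \nu)=\sum_i q_i\otimes g_i\nu ,\]
and hence $g_i\nu=0$ for all $i$. The map $g\mapsto(\varepsilon\otimes\id)(g\nu)$ is the homomorphism $u(\g)\to u(F)=A$ of Corollary~\ref{c:current}. This proves the claim.

Now, for $\xi\in u(W)$, write $q_i\xi=\sum_l g_{il}q_l$ with $g_{il}\in u(\g)$. The assignment $\xi\mapsto(g_{il})$ is an injective algebra homomorphism $u(W)\to\Mat_r(u(\g))$. If $\xi\in T$, then each $q_i\xi$ lies in $T$, so all the $g_{il}$ lie in $J$ by the claim. Thus $T$ embeds in the locally nilpotent algebra $\Mat_r(J)$.
\end{proof}

\begin{Thm}\label{t:singular}
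For every sequence of alphabets $\PP$, the singular ideal of $u(L(\PP))$ is locally nilpotent.
\end{Thm}
\begin{proof}
A finite subset of $I$ is the image of a finite set $Z\subseteq\ker\Psi_n$, for some $n$. Take $\Lambda=\Lambda_{(n)}$ and let $Q$ be the restricted Lie algebra generated by $D_{n,a}$ and $D_{n,b}$. It is finite dimensional, and it is graded because these derivations have degree $1$. Hence $u^+(Q)$ is finite dimensional and positively graded, so it is nilpotent.

By \eqref{eq:Psi}, the map $\Psi_n$ restricts to a homomorphism $F\to W$ with kernel $\h=F\cap\ker\Psi_n$. This induces an embedding $u(F/\h)\to u(W)$. The composite
\[A\to u(F/\h)\to u(W)\xrightarrow{\ \pi\ }\End(\Lambda)\otimes A\]
is $\Psi_n$, as one sees on the generators. So the image of $Z$ in $u(W)$ lies in $\ker\pi$. By Proposition~\ref{p:wreath}, it generates a nilpotent subalgebra. The same is then true in $u(F/\h)$, and hence in its quotient $u(L(\PP))$.
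\end{proof}

\begin{Rem}\label{r:groups}
It is essential that $\Lambda$ be local. If $\Lambda=K\times K$ and $Q=0$, then $u(W)=A\otimes A$ and $\ker\pi=u^+(F)\otimes u^+(F)$ has no non-zero nilpotent elements. This is the situation for self-similar groups. There, the elements $(1-g)(1-h)$ with $g,h$ supported below different letters are singular, as in~\cite{SS}, but they need not be nilpotent.
\end{Rem}

\section{Nilpotence and the essential algebra}\label{s:criteria}

Fix a sequence of alphabets $\PP$ and put $L=L(\PP)$. We first determine which elements of degree $1$, with coefficients in an arbitrary algebra, are nilpotent. We then reduce the general case to this one.

\subsection{Elements of degree one}
Let $B$ be a unital $K$-algebra and let $M=(M_a,M_b)$ be a pair of elements of $B$. For $f\in A$, denote by $f(M)\in B$ the result of substituting $M_x$ for $x$. Put
\[\beta_M=M_a\otimes a+M_b\otimes b\in B\otimes A,\]
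so that $\beta_M^k=\sum_{|w|=k}w(M)\otimes w$. Recall that $P(M)=(\varphi_P(M)M_a,\varphi_P(M)M_b)$. The point of the next lemma is that passing to sections does not enlarge the coefficient algebra.

\begin{Lem}\label{l:step}
Let $P$ be an alphabet, let $\ida$ be an ideal of $A$ and put $\idb=\psi_P^{-1}(\End(\Lambda)\otimes\ida)$. Then $\beta_M$ is nilpotent in $B\otimes A/\idb$ if and only if $\beta_{P(M)}$ is nilpotent in $B\otimes A/\ida$.
\end{Lem}
\begin{proof}
Let $\beta$ and $\gamma$ be the images of $\beta_M$ and $\beta_{P(M)}$ in $B\otimes A/\ida$, so $\gamma=(\varphi_P(M)\otimes 1)\beta$. The recursion embeds $B\otimes A/\idb$ in $\End(\Lambda)\otimes B\otimes A/\ida$. It sends $\beta_M$ to $\delta+\sigma$, where
\[\delta=\sum_{x\in X}\partial_x\otimes M_x\otimes 1,\qquad \sigma=\mu\otimes\beta .\]
We have $\delta^i=\sum_{|w|=i}\partial_w\otimes w(M)\otimes 1$. Hence $\delta^{e+1}=0$, and \eqref{eq:sandwich} yields
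\begin{equation}\label{eq:products}
\sigma\delta^i\sigma=0\quad (i\geq 0,\ i\neq e),\qquad \sigma(\delta^e\sigma)^k=\mu\otimes\beta\gamma^k\quad(k\geq 0).
\end{equation}

Suppose that $\gamma^k=0$. By \eqref{eq:products}, a monomial in $\delta,\sigma$ vanishes if $\sigma$ occurs in it more than $k$ times. If $\sigma$ occurs at most $k$ times and the length exceeds $k+(k+1)e$, then the monomial has $\delta^{e+1}$ as a factor. Thus $\delta+\sigma$ is nilpotent.

Conversely, \eqref{eq:products} gives
\[\sigma(\delta+\sigma)^{k(e+1)-1}\sigma=\sigma(\delta^e\sigma)^k=\mu\otimes\beta\gamma^k\]
for $k\geq 1$. If $\delta+\sigma$ is nilpotent, then $\beta\gamma^k=0$ for some $k$. Multiplying on the left by $\varphi_P(M)\otimes 1$ gives $\gamma^{k+1}=0$.
\end{proof}

Put $M^{(0)}=M$ and $M^{(n)}=P_n(M^{(n-1)})$. Thus $\PP$ kills $M$ precisely when $M^{(n)}=(0,0)$ for some $n$.

\begin{Thm}\label{t:linear}
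The image of $\beta_M$ in $B\otimes u(L)$ is nilpotent if and only if $\PP$ kills $M$.
\end{Thm}
\begin{proof}
By Theorem~\ref{t:singular}, the ideal $B\otimes I$ is nil. So $\beta_M$ is nilpotent in $B\otimes u(L)$ if and only if it is nilpotent in $B\otimes A/S$. This happens if and only if it is nilpotent in $B\otimes A/\ker\Psi_n$ for some $n$.

For fixed $n$, define $\ida_n=0$ and $\ida_{j-1}=\psi_j^{-1}(\End(\Lambda_j)\otimes\ida_j)$ for $1\leq j\leq n$. Then $\ida_0=\ker\Psi_n$. Applying Lemma~\ref{l:step} $n$ times, we see that $\beta_M$ is nilpotent in $B\otimes A/\ker\Psi_n$ if and only if $\beta_{M^{(n)}}$ is nilpotent in $B\otimes A$. The latter means that $w(M^{(n)})=0$ for all sufficiently long words $w$.

This certainly holds if $M^{(n)}=(0,0)$. Conversely, the entries of $M^{(n+k)}$ are linear combinations of elements $w(M^{(n)})$ with $|w|\geq 2^k$. So if all long words vanish at $M^{(n)}$, then $\PP$ kills $M$.
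\end{proof}

\begin{Cor}\label{c:infinite}
The Lie algebra $L$ is infinite dimensional.
\end{Cor}
\begin{proof}
Take $B=A$ and $M=(a,b)$. We claim that $M^{(n)}=(f_na,f_nb)$ with $f_n$ non-zero and homogeneous. This holds for $n=0$. Two linearly independent elements of $A_d$, with $d\geq 1$, generate a free subalgebra freely, because multiplication identifies $A_d^{\otimes k}$ with $A_{dk}$. So if the claim holds for $n$, then $\varphi_{P_{n+1}}(M^{(n)})$ is non-zero and homogeneous. As $A$ is a domain, the claim follows for $n+1$.

By Theorem~\ref{t:linear}, the element $\beta_M$ is not nilpotent in $A\otimes u(L)$. Hence $u(L)_k\neq 0$ for all $k$, and $L$ is infinite dimensional by the PBW theorem.
\end{proof}

\subsection{Arbitrary elements}
The next lemma is the familiar linearization of rational series. Arguments of this kind are standard in the study of graded radicals, cf.~\cite{Bartholdi}. We give the proof in the form needed here.

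\begin{Lem}\label{l:linearize}
Let $B$ be a unital $K$-algebra such that $\PP$ kills every pair in $\Mat_m(B)$, for all $m$. Then $1-\gamma$ is invertible in $B\otimes u(L)$ for every $\gamma\in B\otimes u^+(L)$.
\end{Lem}
\begin{proof}
Lift $\gamma$ to $\widetilde\gamma=\sum_{1\leq|v|\leq d}\gamma_v\otimes v\in B\otimes A$. In the ring of non-commutative power series over $B$, write $(1-\widetilde\gamma)^{-1}=\sum_w c_w\otimes w$. Let $\varnothing$ denote the empty word. Then $c_\varnothing=1$ and, for $x\in X$,
\[c_{wx}=\sum_{w=w'v,\ |v|<d}c_{w'}\gamma_{vx}.\]

Let $Y$ be the set of words of length less than $d$. For a word $w$, let $s(w)\in B^Y$ be the row vector whose $v$-entry is $c_{w'}$ if $w=w'v$, and is $0$ if $v$ is not a suffix of $w$. For $x\in X$, let $M_x$ be the $Y\times Y$ matrix whose row $v$ has $\gamma_{vx}$ in column $\varnothing$, has $1$ in column $vx$ if $|vx|<d$, and is zero elsewhere. The recurrence shows that $s(wx)=s(w)M_x$. Since $s(\varnothing)$ is the standard basis vector at $\varnothing$, the coefficient $c_w$ is the $(\varnothing,\varnothing)$-entry of $w(M)$.

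Consequently, $\sum_{|w|=k}c_w\otimes w$ is an entry of $\beta_M^k$. By Theorem~\ref{t:linear}, it vanishes in $B\otimes u(L)$ for all large $k$. The image of the series in the completion $\prod_k B\otimes u(L)_k$ is therefore a finite sum, and it is an inverse of $1-\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
The first two assertions are Corollary~\ref{c:infinite} and Theorem~\ref{t:singular}.

For (1), the ideal $E\otimes u^+(L)$ has codimension one over $E$. So $E\otimes u(L)$ is local if and only if this ideal is its Jacobson radical. If $\PP$ kills all pairs of matrices over $E$, then this is the case by Lemma~\ref{l:linearize}. Conversely, suppose that $E\otimes u(L)$ is local and let $M$ be a pair in $\Mat_m(E)$. Then $\beta_M$ lies in the radical of $\Mat_m(E\otimes u(L))$, so $1-\beta_M$ is invertible. The component of degree $k$ of the inverse is $\beta_M^k$. Hence $\beta_M$ is nilpotent, and $\PP$ kills $M$ by Theorem~\ref{t:linear}.

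For (2), let $\gamma\in\Mat_m(R)\otimes u^+(L)$ and let $z$ be a central indeterminate. Lemma~\ref{l:linearize} applies to $B=\Mat_m(R[z])$. It shows that $1-z\gamma$ has an inverse which is a polynomial in $z$. That inverse must be $\sum_k z^k\gamma^k$, so $\gamma$ is nilpotent.
\end{proof}

\section{Examples from self-similar restricted Lie algebras}

It remains to choose the alphabets. Large alphabets will kill all pairs of matrices over all commutative rings. One-dimensional alphabets will kill the pairs defined over the ground field, while sparing a transcendental pair.

\subsection{An algebraic Hopf algebra that is not locally finite}
Let $N=p^j$ with $j\geq 1$. Consider the following $2\times 2$ matrices over $K[\tau]/(\tau^N)$:
\[t=\begin{pmatrix}\tau&0\\0&0\end{pmatrix},\qquad v_i=\begin{pmatrix}0&\tau^i\\0&0\end{pmatrix}\quad(0\leq i<N).\]
They satisfy $t^N=0$, $v_iv_l=0$ and $[t,v_i]=v_{i+1}$, where $v_N=0$. So the elements
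\[t,\ t^p,\ \ldots,\ t^{p^{j-1}},\ v_0,\ \ldots,\ v_{N-1}\]
form a basis of a restricted Lie algebra $\mathcal L_N$ generated by $t$ and $v_0$. It is a Lie analogue of the finite lamplighter group $C_p\wr C_N$. The span $V$ of the $v_i$ is an abelian ideal with zero $p$-map.

Give $t^{p^i}$ degree $p^i$ and $v_i$ degree $i+1$. Then $a\mapsto t$, $b\mapsto v_0$ makes $\mathcal L_N$ an alphabet. By \eqref{eq:top}, its top degree is
\begin{equation}\label{eq:quadratic}
e=(N-1)+(p-1)\frac{N(N+1)}{2}\geq\frac{N^2}{2}.
\end{equation}
Thus some word of length quadratic in $N$ is non-zero in $u(\mathcal L_N)$. In contrast, we now show that a linear element with matrix coefficients has nilpotency index at most linear in $N$.

\begin{Prop}\label{p:identity}
Let $R$ be a commutative $K$-algebra and let $M$ be a pair in $\Mat_m(R)$. Then
\[(M_a\otimes t+M_b\otimes v_0)^{pmN}=0\quad\text{in }\Mat_m(R)\otimes u(\mathcal L_N).\]
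Consequently, $\varphi_{\mathcal L_N}(M)=0$ whenever $N\geq 2pm$.
\end{Prop}
\begin{proof}
Let $C=u(V)=K[v_0,\ldots,v_{N-1}]/(v_0^p,\ldots,v_{N-1}^p)$ and $C^+=u^+(V)$. The ring $R\otimes C$ is commutative of characteristic $p$. Hence each element of the ideal $R\otimes C^+$ has $p$-th power zero.

By the PBW theorem, $u(\mathcal L_N)$ is a free right $C$-module with basis $1,t,\ldots,t^{N-1}$. Left multiplication therefore embeds $u(\mathcal L_N)$ in $\Mat_N(C)$. The matrix of $t$ is a nilpotent shift. The matrix of $v_0$ has entries in $C^+$, because $v_0t^i\in u(\mathcal L_N)V$.

Thus $\beta=M_a\otimes t+M_b\otimes v_0$ is faithfully represented by an $mN\times mN$ matrix over $R\otimes C$ that is strictly block triangular modulo $R\otimes C^+$. Its characteristic polynomial $\chi(z)$ is then congruent to $z^{mN}$ modulo $R\otimes C^+$. It follows that $\chi(z)^p=z^{pmN}$. The Cayley--Hamilton theorem now gives $\beta^{pmN}=\chi(\beta)^p=0$.

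If $N\geq 2pm$, then $e\geq pmN$ by \eqref{eq:quadratic}. So
\[0=\beta^e=\sum_{|w|=e}w(M)\otimes\overline w .\]
Applying $\id\otimes\omega$ yields $\varphi_{\mathcal L_N}(M)=0$.
\end{proof}

The following theorem is Theorem~A with an explicit choice of Lie algebra.

\begin{Thm}\label{t:A}
Let $\PP=(\mathcal L_p,\mathcal L_{p^2},\mathcal L_{p^3},\ldots)$ over $\Fp$, and let $L=L(\PP)$. Then $L$ is two-generated and infinite dimensional, and $\Mat_m(R\otimes u^+(L))$ is nil for all $m$ and all commutative $\Fp$-algebras $R$. For every field $K$ of characteristic $p$, the Hopf algebra $u(K\otimes_{\Fp} L)$ is algebraic and local.
\end{Thm}
\begin{proof}
Let $M$ be a pair in $\Mat_m(R)$ and choose $j$ with $p^j\geq 2pm$. Then $M^{(j-1)}$ is again a pair in $\Mat_m(R)$, so $M^{(j)}=(0,0)$ by Proposition~\ref{p:identity}. Thus $\PP$ kills $M$, and Theorem~C gives the assertions about $L$ and the matrix rings. Finally, $u(K\otimes_{\Fp}L)=K\otimes_{\Fp}u(L)$. Each element of this algebra is the sum of a scalar and a nilpotent, so the algebra is algebraic and local.
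\end{proof}

In particular, over every field of characteristic $p$, the only simple restricted module of this Lie algebra is the trivial one. Moreover, its image in any restricted representation generates a nil associative algebra.

\begin{proof}[Proof of Theorem~A$^\prime$]
In positive characteristic, Theorem~\ref{t:A} provides a counterexample. Suppose that $K$ is algebraically closed of characteristic $0$, and let $H$ be a finitely generated algebraic cocommutative Hopf algebra over $K$. By the Cartier--Gabriel--Kostant theorem~\cite[Section~5.6]{Montgomery}, $H$ is a smash product $U(\g)\#KG$ for a Lie algebra $\g$ and a group $G$. Non-zero elements of $\g$ are transcendental in $U(\g)$, so $\g=0$. Hence $H=KG$, with $G$ finitely generated. By the theorem of Herstein quoted in the introduction~\cite{Passman}, the group $G$ is finite.
\end{proof}

\subsection{A Jacobson radical that is not nil}
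Assume now that $K$ is algebraically closed of characteristic $p$. For $0\neq c=(c_a,c_b)\in K^2$, let $\mathcal T_c$ be the alphabet $Kt$, with $t$ of degree $1$, $t^{[p]}=0$ and $x\mapsto c_xt$ for $x\in X$. Then $u(\mathcal T_c)=K[t]/(t^p)$ and $e=p-1$. The dual algebra is $\Lambda\cong K[y]/(y^p)$, with $y$ of degree $-1$. Normalizing $\omega$ by $\omega(t^{p-1})=1$, we get
\[\varphi_{\mathcal T_c}=(c_aa+c_bb)^{p-1}.\]

The next lemma lowers the rank of a matrix product by a suitable choice of weights. This device is familiar from constructions of nil algebras by weighted shifts, and we claim no novelty for it.

\begin{Lem}\label{l:rank}
Every pair $M$ in $\Mat_m(K)$ is sent to $(0,0)$ by a composite of at most $m$ maps of the form $M\mapsto\mathcal T_c(M)$.
\end{Lem}
\begin{proof}
Let $U(M)\subseteq K^m$ be the sum of the images of $M_a$ and $M_b$. It is invariant under both matrices. Suppose that $U(M)\neq 0$. The determinant of $c_aM_a+c_bM_b$ on $U(M)$ is a homogeneous polynomial in $c$ of positive degree, or is zero. In either case it vanishes at some $c\neq 0$. For this $c$, the space
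\[U(\mathcal T_c(M))=(c_aM_a+c_bM_b)^{p-1}U(M)\]
has smaller dimension than $U(M)$. The lemma follows by repeating this step.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Since $K$ is countable, we can list all pairs in $\Mat_m(K)$, for all $m$, in a single sequence. We build $\PP$ in stages. At stage $i$, apply the alphabets chosen so far to the $i$-th pair. Then use Lemma~\ref{l:rank} to append a non-empty finite list of alphabets $\mathcal T_c$ that sends the result to $(0,0)$. The resulting sequence $\PP$ kills every pair of matrices over $K$. Put $L=L(\PP)$. By Theorem~C, the algebra $u(L)$ is local, which proves (1).

Let $E$ be a proper extension of $K$ and choose $z\in E\setminus K$. For $\lambda\in E^\times$, we have
\[\mathcal T_c(\lambda,\lambda z)=(\lambda',\lambda'z),\qquad \lambda'=\lambda^p(c_a+c_bz)^{p-1}\neq 0.\]
So $\PP$ does not kill the pair $(1,z)$, and (3) follows from Theorem~C.

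By Theorem~\ref{t:linear}, the element $a+zb$ is not nilpotent in $E\otimes u(L)$. As it is homogeneous of degree $1$, the element $1-a-zb$ is not invertible. On the other hand, $1-a$ is invertible in $u(L)$ by (1), and
\[h=(1-a)^{-1}b\]
lies in the Jacobson radical $u^+(L)$. If $h$ were nilpotent, then $1-a-zb=(1-a)(1-zh)$ would be invertible. This proves (2).

It remains to bound $\dim L_k$. The case $k=1$ is clear, so suppose that $p^{n-1}<k\leq p^n$ with $n\geq 1$. In the grading of Subsection~\ref{ss:sequence}, we have $d_j=p^j$ and
\[\Lambda_{(n)}=K[y_1,\ldots,y_n]/(y_1^p,\ldots,y_n^p),\qquad\deg y_j=-p^{j-1}.\]
This algebra is one-dimensional in each of the degrees $1-p^n,\ldots,0$ and is zero in all others. The space $L_k$ is a quotient of $\Psi_n(F_k)$. By \eqref{eq:Psi}, the latter lies in the component of degree $k$ of
\[(\operatorname{Der}(\Lambda_{(n)})\otimes 1)\oplus(\Lambda_{(n)}\otimes F).\]
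A derivation of degree $k>p^{n-1}$ annihilates every $y_j$, so it is zero. For $l\geq 2$, the space $\Lambda_{(n)}\otimes F_l$ lives in degrees greater than $p^n$. Finally, the component of degree $k$ of $\Lambda_{(n)}\otimes F_1$ has dimension $2$. Therefore $\dim L_k\leq 2$.
\end{proof}

\begin{Rem}
Countability cannot be dropped from Theorem~B, by Amitsur's theorem~\cite{Amitsur}. Algebraic closure was needed only for Lemma~\ref{l:rank}. We do not know whether a restricted enveloping algebra over a finite field can have a Jacobson radical that is not nil.
\end{Rem}

\end{document}
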